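\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\scal}{\mathrm{scal}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\W}{\mathcal{W}}
\begin{document}

\title[Pinched manifolds are area-rigid]{Pinched Manifolds are Area-rigid, with a Pinching Constant Independent of the Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

A central question about scalar curvature is which metrics cannot be enlarged without lowering the scalar curvature at some point. In 1998, M.~Llarull \cite{Llarull} proved that the round sphere has this property, and M.~Gromov \cite{Gromov} has asked for verifiable criteria which imply it. The classical way of comparing a metric with the round one is by pinching of the sectional curvature. It is therefore natural to ask whether Llarull's theorem holds for all $\delta$-pinched metrics, with a single constant $\delta < 1$ in all dimensions. In this paper we show that it does.

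We call a compact, simply connected Riemannian manifold $M$ \emph{area-rigid} if the following holds. Let $N$ be a compact, connected Riemannian spin manifold of the same dimension, and let $f: N \to M$ be a smooth map of nonzero degree. If $|df(X) \wedge df(Y)| \leq |X \wedge Y|$ for all $X,Y$ and $\scal_N \geq \scal_M \circ f$, then $f$ is an isometry. All manifolds are without boundary. We call $M$ $\delta$-pinched if its sectional curvatures lie in $[\delta,1]$, and pointwise $\delta$-pinched if $K(\pi_1) \geq \delta \, K(\pi_2) > 0$ for any two planes $\pi_1,\pi_2$ at the same point.

\begin{theorem}
\label{main}
There is a constant $\delta < 1$, independent of $n$, such that every compact, simply connected, $\delta$-pinched manifold of dimension $n \geq 4$ is area-rigid.
\end{theorem}

In even dimensions the constant is explicit, and a pointwise hypothesis suffices.

\begin{theorem}
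\label{even}
Every compact, simply connected, pointwise $3/4$-pinched manifold of even dimension $n \geq 4$ is area-rigid.
\end{theorem}

Passing to the universal cover, we obtain a statement for any fundamental group: if $g$ is pinched as in one of these theorems, then $g$ is the only metric $g' \geq g$ with $\scal_{g'} \geq \scal_g$.

In 2002, S.~Goette and U.~Semmelmann \cite{Goette-Semmelmann} extended Llarull's argument to manifolds with nonnegative curvature operator and nonzero Euler characteristic. Combined with the estimates of J.P.~Bourguignon and H.~Karcher \cite{Bourguignon-Karcher}, their work gives Theorem \ref{even} with a pinching constant of the form $1 - O(1/n)$. In odd dimensions, Y.~Li, G.~Su, and X.~Wang \cite{Li-Su-Wang} treated strictly convex hypersurfaces by means of spectral flow. R.~Bettiol and M.J.~Goodman \cite{Bettiol-Goodman} obtained results under assumptions on the sectional curvature, using the special algebra of dimension four. Theorem \ref{main} cannot be reduced to positivity of the curvature operator. Indeed, for each $\delta < 1$ there are $\delta$-pinched spheres of arbitrarily large dimension whose curvature operator has at least $c(\delta) \, n^2$ negative eigenvalues at some point (see the end of Section 3).

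For the identity map, the curvature term in Llarull's argument is the Weitzenb\"ock operator $\W(R)$, which is defined by the formula $\Delta = \nabla^*\nabla + \W(R)$ on differential forms. So we need a pinching constant which makes $\W(R)$ nonnegative in all degrees and all dimensions. This is an old difficulty in the Bochner technique. In 1960, M.~Berger \cite{Berger} showed that $1/4$-pinching suffices for two-forms in even dimensions. For forms of arbitrary degree, S.~Gallot and D.~Meyer \cite{Gallot-Meyer} assumed that the curvature operator is nonnegative, and P.~Petersen and M.~Wink \cite{Petersen-Wink} weakened this to a condition on the sum of its lowest $\lceil n/2 \rceil$ eigenvalues. Both conditions fail for the spheres just mentioned. Recently, J.~Ge \cite{Ge}, X.~Li, E.~Matinpour, and P.~Petersen \cite{Li-Matinpour-Petersen}, and S.~Zhang \cite{Zhang} estimated $\W(R)$ in terms of the scalar curvature and the minimum of the sectional curvature. The example of complex projective space shows that estimates of this type can only lead to pinching constants which tend to $1$ as $n \to \infty$.

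Our method comes from the proof of the Differentiable Sphere Theorem by S.~Brendle and R.~Schoen \cite{Brendle-Schoen} (see also H.~Nguyen \cite{Nguyen}). They estimate the quadratic term in Hamilton's curvature ODE only at those frames where the curvature of a complex two-plane is extremal. At such a frame, the first variation removes many terms and the second variation controls the rest. We apply this idea to a different quadratic expression, which is adapted to the Weitzenb\"ock operator rather than to the Ricci flow.

In Section 2, we construct a quadratic map $P$ such that $\W(P(R))$ is a sum of squares which dominates the square of the expectation of $\W(R)$. This uses the fact that the anticommutator of two cubic elements of a Clifford algebra has degree at most four. The same fact underlies the representability conditions of R.~Erdahl \cite{Erdahl} and the estimates of M.~Christiansen \cite{Christiansen} for fermionic density matrices. The map $P$ does not preserve the Bianchi identity, so we work with all Hermitian operators on $\wedge^2 \mathbb{C}^n$. In Section 3, we use the first and second variation at extremal frames to show that a vector field built from $P$ points into the set of pinched operators. The outcome is the following estimate.

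\begin{theorem}
\label{weitzenboeck}
Let $R$ be an algebraic curvature tensor on $\mathbb{R}^n$, $n \geq 4$, with sectional curvatures in $[\kappa-\varepsilon,\kappa+\varepsilon]$. Then each eigenvalue $\lambda$ of $\W(R)$ on $p$-forms satisfies
\[|\lambda - \kappa \, p(n-p)| \leq \frac{5}{3} \, (2+\sqrt{3}) \, \varepsilon \, p(n-p).\]
In particular, if $R$ is $3/4$-pinched, then $\W(R)$ is positive definite on $p$-forms for $1 \leq p \leq n-1$.
\end{theorem}

The constant is less than $7$, whereas an estimate through the curvature operator gives a constant of order $n$. In Section 4, we deduce Theorem \ref{even}. In Section 5, we treat odd dimensions, using a construction of E.~Ruh \cite{Ruh}.

We do not obtain the optimal constants. Complex projective space shows that the constant in Theorem \ref{weitzenboeck} is at least $5/3$, which corresponds to $1/4$-pinching. We do not know whether Theorem \ref{even} holds for all pointwise $1/4$-pinched manifolds.

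\section{A sum of squares formula for the Weitzenb\"ock operator}

Let $V = \mathbb{C}^n$, with orthonormal basis $e_1,\hdots,e_n$. Hermitian products are linear in the first argument. We denote by $\iota_v$ the adjoint of exterior multiplication by $v$ on $\wedge^* V$, and we put $a_i = \iota_{e_i}$. Thus $a_ia_j + a_ja_i = 0$ and $a_ia_j^* + a_j^*a_i = \delta_{ij}$. Endomorphisms $h$ of $V$ and $\Omega$ of $\wedge^2 V$ extend to $\wedge^* V$ by
\begin{align*}
\widehat{h} &= \sum_{i,j} \langle he_j,e_i \rangle \, a_i^*a_j, \\
\widehat{\Omega} &= \sum_{i<j, \, k<l} \langle \Omega(e_k \wedge e_l),e_i \wedge e_j \rangle \, a_i^*a_j^*a_la_k.
\end{align*}
The operator $\widehat{h}$ is the derivation induced by $h$. The operator $\widehat{\Omega}$ vanishes in degrees $0$ and $1$, and equals $\Omega$ in degree $2$.

Let $\mathcal{H}$ be the real vector space of Hermitian endomorphisms of $\wedge^2 V$, and let $I \in \mathcal{H}$ be the identity. By a \emph{frame} we mean an orthonormal pair $\{z,w\}$ in $V$. For $\Omega \in \mathcal{H}$, we write
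\[\Omega(z,w) = \langle \Omega(z \wedge w),z \wedge w \rangle.\]
By polarization in $z$ and in $w$, the values on frames determine $\Omega$. We define endomorphisms $A_{zw}$ and $\Ric(\Omega)$ of $V$ by
\[\langle A_{zw}v,u \rangle = \langle \Omega(z \wedge v),w \wedge u \rangle, \qquad \Ric(\Omega) = \sum_k A_{e_ke_k}.\]
Note that $A_{zw}^* = A_{wz}$ and $\tr(A_{zz}) = \langle \Ric(\Omega)z,z \rangle$. Finally, we set
\[\W(\Omega) = \widehat{\Ric(\Omega)} - 2 \, \widehat{\Omega}.\]
An algebraic curvature tensor $R$ defines an element of $\mathcal{H}$, with the convention that $R_{ijij}$ is a sectional curvature. In this case $\W(R)$ is the usual Weitzenb\"ock operator. We have $\W(I) = p(n-p)$ on $\wedge^p V$.

Fix $\Omega \in \mathcal{H}$, and abbreviate $r = \Ric(\Omega)$. We consider the operators
\[T_i = [a_i,\widehat{\Omega}], \qquad S_i = [a_i,\widehat{r} \,] - T_i.\]
Each $T_i$ is a linear combination of monomials $a_j^*a_la_k$, and $[a_i,\widehat{r} \,] = \sum_j \langle re_j,e_i \rangle \, a_j$.

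\begin{lemma}
\label{linear}
We have $\sum_i a_i^*S_i = \sum_i T_ia_i^* = \W(\Omega)$.
\end{lemma}

\textbf{Proof.}
Counting the factors $a_j^*$ in each monomial gives $\sum_i a_i^*[a_i,\widehat{r} \,] = \widehat{r}$ and $\sum_i a_i^*T_i = 2 \, \widehat{\Omega}$. Hence $\sum_i a_i^*S_i = \W(\Omega)$. The operator $\sum_i (T_ia_i^* + a_i^*T_i)$ is a linear combination of monomials $a_j^*a_k$, so it is determined by its action on $V$. It maps $z \in V$ to $\sum_i a_i\Omega(e_i \wedge z) = rz$. It is therefore equal to $\widehat{r}$, and the second identity follows. \\

Below, $|A|$ denotes the Hilbert--Schmidt norm of an endomorphism $A$, and $\|A\|$ denotes its operator norm.

\begin{proposition}
\label{squares}
There is an element $P(\Omega) \in \mathcal{H}$ such that
\begin{equation}
\label{P}
P(\Omega)(z,w) = \text{\rm Re} \, \langle \widehat{r}\beta,\Omega\beta \rangle - |\Omega\beta|^2 - \tr(A_{zz}A_{ww}) + |A_{zw}|^2
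\end{equation}
for every frame $\{z,w\}$, where $\beta = z \wedge w$. Moreover,
\[\W(P(\Omega)) = \sum_i (S_i^*S_i + T_iT_i^*).\]
\end{proposition}

\textbf{Proof.}
Let $L = \sum_i (S_i^*S_i + T_iT_i^*)$. The terms of degree six in $L$ are the anticommutators $T_i^*T_i + T_iT_i^*$. Since $T_i$ is cubic, the commutation relations reduce these to terms of degree at most four. The operator $L$ is Hermitian, preserves the degree of forms, and vanishes on $\wedge^0 V$. Moving all factors $a_j^*$ to the left, we can therefore write
\[L = \widehat{h} - 2 \, \widehat{P}\]
for some Hermitian endomorphism $h$ of $V$ and some $P \in \mathcal{H}$. We find $h$ and $P$ by evaluating $L$ in degrees $1$ and $2$.

For $z \in V$, we have $S_iz = \langle rz,e_i \rangle$ and $T_i^*z = \Omega(e_i \wedge z)$. This gives
\begin{equation}
\label{h}
\langle hz,z \rangle = |rz|^2 + \sum_i |\Omega(e_i \wedge z)|^2.
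\end{equation}
Now let $\{z,w\}$ be a frame, and $\beta = z \wedge w$. From $S_i\beta = [a_i,\widehat{r} \,]\beta - a_i\Omega\beta$ we obtain
\[\sum_i |S_i\beta|^2 = |rz|^2 + |rw|^2 - 2 \, \text{\rm Re} \, \langle \widehat{r}\beta,\Omega\beta \rangle + 2 \, |\Omega\beta|^2.\]
Put $\varphi_i = \Omega(e_i \wedge z)$ and $\psi_i = \Omega(e_i \wedge w)$. Then $T_i^*\beta = w \wedge \varphi_i - z \wedge \psi_i$, and so
\[|T_i^*\beta|^2 = |\varphi_i|^2 + |\psi_i|^2 - |\iota_w\varphi_i|^2 - |\iota_z\psi_i|^2 + 2 \, \text{\rm Re} \, \langle \iota_z\varphi_i,\iota_w\psi_i \rangle.\]
We have $\iota_v\varphi_i = -A_{zv}e_i$ and $\iota_v\psi_i = -A_{wv}e_i$ for every $v$. Summation over $i$ yields
\[\sum_i |T_i^*\beta|^2 = \sum_i (|\varphi_i|^2 + |\psi_i|^2) - 2 \, |A_{zw}|^2 + 2 \, \tr(A_{zz}A_{ww}).\]
On the other hand, $\langle L\beta,\beta \rangle = \langle hz,z \rangle + \langle hw,w \rangle - 2 \, P(z,w)$. In view of (\ref{h}), this proves that $P$ satisfies (\ref{P}).

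It remains to show that $\Ric(P) = h$. Let $z$ be a unit vector. The right hand side of (\ref{P}) vanishes for $w = z$, so we obtain $\langle \Ric(P)z,z \rangle$ by summing it over an orthonormal basis of vectors $w$ which contains $z$. Let $\sigma = \sum_i |\Omega(e_i \wedge z)|^2$. The four terms contribute
\[|rz|^2 + \tr(A_{zz}r), \qquad -\sigma, \qquad -\tr(A_{zz}r), \qquad 2\sigma,\]
respectively. The total is $\langle hz,z \rangle$, as required. \\

\begin{corollary}
\label{riccati}
Let $\alpha \in \wedge^p V$ be a unit vector, where $1 \leq p \leq n-1$. The linear function
\[\ell(\Omega) = \frac{\langle \W(\Omega)\alpha,\alpha \rangle}{p(n-p)}\]
satisfies $\ell(I) = 1$ and $\ell(P(\Omega)) \geq n \, \ell(\Omega)^2$ for all $\Omega \in \mathcal{H}$.
\end{corollary}

\textbf{Proof.}
By Lemma \ref{linear}, we have
\[\langle \W(\Omega)\alpha,\alpha \rangle = \sum_i \langle S_i\alpha,a_i\alpha \rangle = \sum_i \langle a_i^*\alpha,T_i^*\alpha \rangle.\]
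Since $\sum_i |a_i\alpha|^2 = p$ and $\sum_i |a_i^*\alpha|^2 = n-p$, the Cauchy--Schwarz inequality implies
\[\Big ( \frac{1}{p} + \frac{1}{n-p} \Big ) \, \langle \W(\Omega)\alpha,\alpha \rangle^2 \leq \sum_i (|S_i\alpha|^2 + |T_i^*\alpha|^2).\]
By Proposition \ref{squares}, the right hand side is $p(n-p) \, \ell(P(\Omega))$. The left hand side is $n \, p(n-p) \, \ell(\Omega)^2$. \\

\section{Pinching is preserved by a quadratic vector field}

In this section, we study the compact convex set
\[\mathcal{K} = \{\Omega \in \mathcal{H}: \text{$0 \leq \Omega(z,w) \leq 1$ for all frames $\{z,w\}$}\}.\]
Following \cite{Brendle-Schoen}, we estimate $P(\Omega)$ only at those frames where one of the two inequalities is an equality. We first record the consequences of the first and second variation.

\begin{lemma}
\label{variation}
Let $\Omega \in \mathcal{K}$, and let $\{z,w\}$ be a frame with $\Omega(z,w) = 0$. Let $U$ be the orthogonal complement of $\{z,w\}$, and put
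\[\gamma = \Omega(z \wedge w), \qquad A = A_{zz}, \qquad B = A_{ww}, \qquad C = A_{zw}.\]
Then the following statements hold:
\begin{itemize}
\item[(i)] $\gamma$ lies in $\wedge^2 U$. The operators $A,B,C$ annihilate $z$ and $w$, and map $U$ to itself. On $U$, we have $0 \leq A \leq 1$ and $0 \leq B \leq 1$.
\item[(ii)] $2 \, |C|^2 \leq \tr(A) + \tr(B)$ and $2 \, |\gamma|^2 \leq n-2$.
\end{itemize}
\end{lemma}

\textbf{Proof.}
Fix $u,v \in U$, and put $\zeta = (z+su) \wedge (w+tv)$ for $s,t \in \mathbb{C}$. The function $\langle \Omega\zeta,\zeta \rangle$ is nonnegative, and it is zero for $s = t = 0$. Its linear part must vanish, so $\gamma$ is orthogonal to $u \wedge w$ and $z \wedge v$. It is also orthogonal to $z \wedge w$. Hence $\gamma \in \wedge^2 U$. It follows that $A$, $B$, $C$, and $C^*$ annihilate $z$ and $w$, and consequently $A,B,C$ preserve $U$. For a unit vector $v \in U$, we have $\langle Av,v \rangle = \Omega(z,v) \in [0,1]$, and similarly for $B$. This proves (i).

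The quadratic part of $\langle \Omega\zeta,\zeta \rangle$ is nonnegative. This means that
\[|s|^2 \, \langle Bu,u \rangle + |t|^2 \, \langle Av,v \rangle - 2 \, \text{\rm Re} \big ( \bar{s}t \, \langle Cv,u \rangle \big ) + 2 \, \text{\rm Re} \big ( \bar{s}\bar{t} \, \langle \gamma,u \wedge v \rangle \big ) \geq 0.\]
The arguments of $\bar{s}t$ and $\bar{s}\bar{t}$ can be prescribed independently. Therefore,
\[|\langle Cv,u \rangle| + |\langle \gamma,u \wedge v \rangle| \leq \langle Bu,u \rangle^{1/2} \, \langle Av,v \rangle^{1/2}\]
for all $u,v \in U$. Together with (i), this gives
\[|Cv|^2 \leq \langle Av,v \rangle, \qquad |C^*u|^2 \leq \langle Bu,u \rangle, \qquad |\iota_u\gamma|^2 \leq |u|^2.\]
We obtain (ii) by summing these inequalities over an orthonormal basis of $U$. \\

\begin{proposition}
\label{extremal}
Let $\Omega \in \mathcal{K}$, and let $\{z,w\}$ be a frame.
\begin{itemize}
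\item[(i)] If $\Omega(z,w) = 0$, then $P(\Omega)(z,w) < n/2$.
\item[(ii)] If $\Omega(z,w) = 1$, then $P(\Omega)(z,w) > -n/2$.
\end{itemize}
\end{proposition}

\textbf{Proof.}
Let $\beta = z \wedge w$. Observe that $\widehat{r}\beta = rz \wedge w + z \wedge rw$ is orthogonal to $\wedge^2 U$. In case (i), formula (\ref{P}) and Lemma \ref{variation} give
\[P(\Omega)(z,w) = |C|^2 - \tr(AB) - |\gamma|^2 \leq \frac{1}{2} \, \tr(A+B) - \tr(AB).\]
With traces taken over $U$, the right hand side equals
\[\frac{n-2}{2} - \frac{1}{2} \, \tr(AB) - \frac{1}{2} \, \tr((1-A)(1-B)).\]
Both traces are nonnegative, and (i) follows.

In case (ii), we apply Lemma \ref{variation} to $I - \Omega \in \mathcal{K}$, and let $\gamma,A,B,C$ be the quantities associated with $I - \Omega$. The quantities associated with $\Omega$ are then as follows. We have $\Omega\beta = \beta - \gamma$. On $U$, the operators $A_{zz}$, $A_{ww}$, $A_{zw}$ equal $1-A$, $1-B$, $-C$. On the span of $z$ and $w$, they map $v$ to $\langle v,w \rangle \, w$, $\langle v,z \rangle \, z$, $-\langle v,w \rangle \, z$. Therefore,
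\begin{align*}
\langle \widehat{r}\beta,\Omega\beta \rangle &= \tr(A_{zz}) + \tr(A_{ww}) = 2n-2 - \tr(A+B), \\
|\Omega\beta|^2 &= 1 + |\gamma|^2, \\
\tr(A_{zz}A_{ww}) &= n-2 - \tr(A+B) + \tr(AB), \\
|A_{zw}|^2 &= 1 + |C|^2.
\end{align*}
Using $\tr(AB) \leq n-2$ and $2 \, |\gamma|^2 \leq n-2$, we conclude that
\[P(\Omega)(z,w) = n - \tr(AB) - |\gamma|^2 + |C|^2 \geq 3 - \frac{n}{2}.\]
This proves (ii). \\

\begin{corollary}
\label{invariance}
Let $\Omega \in \mathcal{K}$, and define
\[Y(\Omega) = \frac{1}{2} \, I - \Omega - \frac{1}{n} \, P(\Omega).\]
Then $\Omega + t \, Y(\Omega) \in \mathcal{K}$ for all sufficiently small $t > 0$.
\end{corollary}

\textbf{Proof.}
By Proposition \ref{extremal}, the function $Y(\Omega)(z,w)$ is positive near the frames with $\Omega(z,w) = 0$, and negative near the frames with $\Omega(z,w) = 1$. The claim follows from the compactness of the space of frames. \\

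\begin{proposition}
\label{hermitian}
Suppose that $\Omega \in \mathcal{H}$ satisfies $|\Omega(z,w)| \leq 1$ for all frames. Then the operator norm of $\W(\Omega)$ on $\wedge^p V$ is at most $(2+\sqrt{3}) \, p(n-p)$.
\end{proposition}

\textbf{Proof.}
For $p = 0$ and $p = n$, we have $\W(\Omega) = 0$ by Lemma \ref{linear}. Otherwise, fix a unit vector $\alpha \in \wedge^p V$, and define $\ell$ as in Corollary \ref{riccati}. Let $\Omega_0$ be a point where $\ell$ attains its minimum on $\mathcal{K}$, and write $\ell(\Omega_0) = -b$. Corollary \ref{invariance} and Corollary \ref{riccati} imply
\[0 \leq \ell(Y(\Omega_0)) \leq \frac{1}{2} + b - b^2.\]
Thus $2b \leq 1+\sqrt{3}$. Since $\frac{1}{2} \, (I \pm \Omega) \in \mathcal{K}$, we have $1 \pm \ell(\Omega) \geq -2b$. Hence $|\ell(\Omega)| \leq 2+\sqrt{3}$ for every choice of $\alpha$. \\

\textbf{Proof of Theorem \ref{weitzenboeck}.}
The sectional curvatures of $S = R - \kappa I$ lie in $[-\varepsilon,\varepsilon]$. Berger's inequality \cite{Berger} states that
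\begin{equation}
\label{berger}
|S(v_1,v_2,v_3,v_4)| \leq \frac{4}{3} \, \varepsilon
\end{equation}
for orthonormal vectors $v_1,\hdots,v_4 \in \mathbb{R}^n$. For a frame $\{z,w\}$, the number $S(z,w)$ depends only on the complex plane spanned by $z$ and $w$. By the Takagi factorization, we may assume that the complex bilinear extension of the Euclidean metric is diagonal in the basis $\{z,w\}$, with real entries. Write $z = x+iy$ and $w = u+iv$. The real vectors $x,y,u,v$ are then mutually orthogonal. The first Bianchi identity gives
\begin{align*}
S(z,w) &= S(x,u,x,u) + S(x,v,x,v) + S(y,u,y,u) + S(y,v,y,v) \\
&- 2 \, S(x,y,u,v).
\end{align*}
Since $|x|^2 + |y|^2 = |u|^2 + |v|^2 = 1$, it follows that
\[|S(z,w)| \leq \varepsilon + \frac{8}{3} \, \varepsilon \, |x| \, |y| \, |u| \, |v| \leq \frac{5}{3} \, \varepsilon.\]
The estimate now follows from Proposition \ref{hermitian}. If $R$ is $3/4$-pinched, we can take $\kappa = 7\varepsilon > 0$, and we have $\frac{5}{3} \, (2+\sqrt{3}) < 7$. \\

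As a first consequence, the eigenvalue estimate of Gallot and Meyer holds, up to a factor, under an assumption on the sectional curvature alone.

\begin{corollary}
Let $M$ be a compact $\delta$-pinched manifold of dimension $n \geq 4$, where $\delta > 3/4$. For $1 \leq p \leq n/2$, each eigenvalue of the Hodge Laplacian on $p$-forms is at least $(4\delta-3) \, p(n-p+1)$.
\end{corollary}

\textbf{Proof.}
Theorem \ref{weitzenboeck} gives $\W(R) \geq (4\delta-3) \, p(n-p)$. By \cite{Gallot-Meyer}, every $p$-form with $p \leq n/2$ satisfies $(n-p+1) \, |\nabla\alpha|^2 \geq |d\alpha|^2 + |d^*\alpha|^2$. Thus an eigenvalue $\lambda$ satisfies $\lambda \geq \frac{\lambda}{n-p+1} + (4\delta-3) \, p(n-p)$, which is the assertion. \\

We end this section with the example mentioned in the introduction. Given $\eta > 0$, choose an integer $m > 1/\eta$ and anticommuting orthogonal complex structures $J_1,\hdots,J_m$ on some $\mathbb{R}^d$. Let them act on the first factor of $\mathbb{R}^n = \mathbb{R}^d \otimes \mathbb{R}^k$, and let $\omega_1,\hdots,\omega_m$ be their K\"ahler forms. The curvature tensor
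\[R = I - \eta \sum_{j=1}^m (\wedge^2 J_j + 2 \, \omega_j \otimes \omega_j)\]
has sectional curvatures $1 - 3\eta \sum_j \langle J_jx,y \rangle^2 \in [1-3\eta,1]$. On the subspace $\mathrm{id} \otimes \mathfrak{so}(k)$, it has the negative eigenvalue $1 - \eta m$. To realize $R$ at a point of $S^n$, add $-\frac{1}{3} \, \chi(|x|) \, (R-I)_{iajb} \, x^ax^b$ to the round metric in normal coordinates. Here $\chi$ is a cutoff function with small support which varies slowly in $\log |x|$. The resulting curvature tensor is as close as we like to $I + \chi \, (R-I)$.

\section{Area-rigidity in even dimensions}

The operators $c_i = a_i^* - a_i$ and $b_i = a_i^* + a_i$ on $\wedge^* \mathbb{C}^n$ are unitary and anticommute in pairs. They satisfy $c_i^2 = -1$ and $b_i^2 = 1$. If $F$ is a real four-tensor which is antisymmetric in the first two and in the last two indices, we define a Hermitian operator by
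\[H(F) = \frac{1}{8} \sum_{i,j,k,l} F_{ijkl} \, c_ic_jb_kb_l.\]
For an algebraic curvature tensor $R$, we have the standard identity
\begin{equation}
\label{clifford}
\W(R) = \frac{1}{4} \, \scal + H(R).
\end{equation}
(Both sides are linear and $O(n)$-equivariant. They agree on the square of $e_1 \wedge e_2$, whose orbit spans the space of curvature tensors.) We will use the following observation twice. Conjugation by one of the generators $c_i,b_i$ changes the sign of those monomials $c_ic_jb_kb_l$ which contain it, and fixes the others.

\begin{proposition}
\label{area}
Let $R$ be a $3/4$-pinched algebraic curvature tensor on $\mathbb{R}^n$, $n \geq 4$. Suppose that $\mu_1 \geq \hdots \geq \mu_n \geq 0$ and $\mu_1\mu_2 \leq 1$, and define $R^\mu_{ijkl} = \mu_i\mu_j \, R_{ijkl}$. Then $\frac{1}{4} \, \scal + H(R^\mu)$ is nonnegative. It is positive definite unless $\mu_1 = \hdots = \mu_n = 1$.
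\end{proposition}

\textbf{Proof.}
We write $H(R^\mu) = \sum_{i<j} \mu_i\mu_j \, H_{ij}$, where
\[H_{ij} = H_{ji} = \frac{1}{2} \, c_ic_j \sum_{k<l} R_{ijkl} \, b_kb_l.\]
Assume first that $\mu_1 \leq 1$. Then $H(R^\mu)$ is the convex combination of the operators $H(R^s)$, $s \in \{-1,1\}^n$, with weights $\prod_i \frac{1}{2} \, (1+s_i\mu_i)$. Each $H(R^s)$ is unitarily conjugate to $H(R)$. Hence $\frac{1}{4} \, \scal + H(R^\mu) \geq 0$ by (\ref{clifford}) and Theorem \ref{weitzenboeck}.

Suppose in addition that $\mu_n < 1$, and let $\psi$ be a null vector of this operator. The sign vectors $(1,\hdots,1,\pm 1)$ both have positive weight. It follows that $\W(R)\psi = 0$ and $\sum_{j<n} H_{nj}\psi = 0$. By Theorem \ref{weitzenboeck}, the first equation implies $\psi \in \wedge^0 \oplus \wedge^n$. The operator $\sum_{j<n} H_{nj}$ maps $\wedge^0$ into $\wedge^0 \oplus \wedge^2$, because the component in degree $4$ vanishes by the first Bianchi identity. Its diagonal entries on $\wedge^0$ and $\wedge^n$ are both equal to $-\frac{1}{2} \sum_j R_{njnj}$. Thus
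\[0 = \sum_{j<n} \langle H_{nj}\psi,\psi \rangle = -\frac{1}{2} \, \Ric_{nn} \, |\psi|^2,\]
and $\psi = 0$.

Assume next that $\mu_1 > 1$, and put $\nu = (1,\mu_1\mu_2,\hdots,\mu_1\mu_n) \in [0,1]^n$. Then
\[H(R^\mu) = \mu_1^{-2} \, H(R^\nu) + (1-\mu_1^{-2}) \sum_{j>1} \nu_j \, H_{1j}.\]
The first case applies to $\nu$, so it suffices to show that $\sum_{j>1} \|H_{1j}\| < \frac{1}{4} \, \scal$. By scaling, we may assume that the sectional curvatures lie in $[6,8]$. We decompose
\[R(e_1 \wedge e_j) = R_{1j1j} \, e_1 \wedge e_j + e_1 \wedge u + e_j \wedge v + \varphi,\]
where $u,v$ are vectors and $\varphi$ is a two-vector in the orthogonal complement of $\{e_1,e_j\}$. The Jacobi operators of $R - 7I$ have norm at most $1$, so $|u| \leq 1$ and $|v| \leq 1$. By (\ref{berger}), the normal form of $\varphi$ consists of at most $(n-2)/2$ decomposable terms of norm at most $4/3$. A decomposable unit two-vector acts in the Clifford algebra with norm $1$. Consequently,
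\[\|H_{1j}\| \leq \frac{1}{2} \, \Big ( 10 + \frac{2(n-2)}{3} \Big ) = \frac{n+13}{3} < \frac{3n}{2}\]
for $n \geq 4$. Since $\scal \geq 6n(n-1)$, the proof is complete. \\

We recall two facts about the Dirac operator (see \cite{Lawson-Michelsohn}). Let $Z$ be a compact spin manifold of even dimension $m$, and let $E$ be a spin vector bundle of rank $m$ over $Z$, with a metric connection. We view its curvature as a four-tensor $F$, with the same sign convention as for $R$. Let $D$ be the Dirac operator of $Z$ twisted by the spinor bundle of $E$. First, if the Euler number of $E$ is nonzero, then $D$ has a nontrivial kernel. Indeed, by the index theorem, the indices for the two half-spinor bundles of $E$ differ by the Euler number, up to sign. Second, orthonormal bases of $T_xZ$ and $E_x$ identify the twisted spinors at $x$ with $\wedge^* \mathbb{C}^m$, and
\begin{equation}
\label{lichnerowicz}
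D^2 = \nabla^*\nabla + \frac{1}{4} \, \scal_Z + H(F).
\end{equation}

\textbf{Proof of Theorem \ref{even}.}
By the main theorem of \cite{Brendle-Schoen}, $M$ is diffeomorphic to $S^n$. In particular, $M$ is spin and $\chi(M) = 2$. Let $f: N \to M$ be as in the definition of area-rigidity. The bundle $E = f^*TM$ has Euler number $2 \deg f \neq 0$, so there is a twisted spinor $\psi \neq 0$ on $N$ with $D\psi = 0$.

At each point, the singular value decomposition of $df$ provides orthonormal bases in which the curvature of $E$ is $R^\mu$. Here $\mu_1 \geq \hdots \geq \mu_n$ are the singular values, and $\mu_1\mu_2 \leq 1$ by assumption. Integrating (\ref{lichnerowicz}) and using $\scal_N \geq \scal_M \circ f$, we obtain
\[0 \geq \int_N |\nabla\psi|^2 + \int_N \Big \langle \Big ( \frac{1}{4} \, \scal_M \circ f + H(R^\mu) \Big ) \psi,\psi \Big \rangle.\]
By Proposition \ref{area}, both integrands vanish identically. Thus $\psi$ is parallel and has no zeros, and the same proposition gives $\mu_1 = \hdots = \mu_n = 1$ at every point. Hence $f$ is a Riemannian covering. Since $M$ is simply connected, $f$ is an isometry. \\

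\section{Area-rigidity in odd dimensions}

In odd dimensions, we use a loop of connections, as in \cite{Li-Su-Wang}. The curvature tensors of these connections have no Bianchi symmetry, so we need a variant of Theorem \ref{weitzenboeck}. Throughout this section, $C$ denotes a constant which is independent of the dimension.

\begin{lemma}
\label{general}
Let $F$ be a four-tensor on $\mathbb{R}^m$ which is antisymmetric in the first two and in the last two indices. If $|F(x,y,u,v)| \leq 1$ for all unit vectors $x,y,u,v$, then $\|H(F)\| \leq 24 \, m^2$.
\end{lemma}

\textbf{Proof.}
Write vectors in $\mathbb{R}^m \oplus \mathbb{R}^m$ as $x = (x',x'')$, and put
\[G(x,y,u,v) = F(x',y',u'',v'') + F(u',v',x'',y'').\]
Subtracting from $G$ its totally antisymmetric part, we obtain an algebraic curvature tensor $S$ on $\mathbb{R}^{2m}$. Its sectional curvatures lie in $[-2,2]$, and $S_{i,j,m+k,m+l} = \frac{2}{3} \, F_{ijkl}$ for $i,j,k,l \leq m$. Theorem \ref{weitzenboeck} and (\ref{clifford}) give $\|H(S)\| \leq 14 \, m^2 + 2 \, m^2$.

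For each of the generators $c_{m+1},\hdots,c_{2m},b_1,\hdots,b_m$ in turn, we replace the operator by the mean of itself and its conjugate. This does not increase the norm, and it removes from $H(S)$ all monomials which contain one of these generators. After relabeling the remaining generators, the result is $\frac{2}{3} \, H(F)$. The norm of an element of a complex Clifford algebra is the same in every faithful unitary module, so the assertion follows. \\

From now on, $M$ is a compact, simply connected manifold of odd dimension $n \geq 5$, with sectional curvatures in $[1-\varepsilon,1+\varepsilon]$. We assume that $\varepsilon$ is smaller than a suitable absolute constant. On the bundle $E = TM \oplus \mathbb{R} \, e_0$, we consider the metric connections
\[\nabla^t_X Y = \nabla_X Y - t \, \langle X,Y \rangle \, e_0, \qquad \nabla^t_X e_0 = t \, X \qquad (-1 \leq t \leq 1).\]
The curvature $F^t$ of $\nabla^t$ is $R - t^2 I$, extended by zero in the direction of $e_0$. By polarization, $|F^1(x,y,u,v)| \leq C\varepsilon$ for unit vectors. The next lemma is due to Ruh \cite{Ruh}. We include a proof in order to make clear that the constant does not depend on $n$.

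\begin{lemma}
\label{ruh}
There is an oriented orthogonal trivialization $\Phi: E \to \mathbb{R}^{n+1}$ in which $\nabla^1 = d + \omega$ with $\|\omega(X)\| \leq C\varepsilon \, |X|$. The map $u = \Phi(e_0): M \to S^n$ is a diffeomorphism.
\end{lemma}

\textbf{Proof.}
Let $x_1,x_2 \in M$ be points at maximal distance. By results of Klingenberg and Berger (see \cite{Cheeger-Ebin}, Chapters 5 and 6), the injectivity radius is at least $\pi/\sqrt{1+\varepsilon} > 3$, and every point has distance at most $\pi/(2\sqrt{1-\varepsilon}) < 2$ from $x_1$ or from $x_2$. Radial parallel transport defines an oriented trivialization $\Phi_i$ over the ball $B_3(x_i)$. Its connection form, evaluated on $X$, is the integral of $F^1(\gamma',J)$ along a radial geodesic $\gamma$, where $J$ is the Jacobi field with boundary values $0$ and $X$. Rauch's theorem gives $|J| \leq C \, |X|$. Thus both connection forms have operator norm at most $C\varepsilon$.

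The annulus $B_3(x_1) \setminus B_2(x_1)$ is contained in $B_2(x_2)$, and its intrinsic diameter is at most $C$, again by Rauch's theorem. On this annulus, the transition function $h = \Phi_2\Phi_1^{-1}$ satisfies $\|dh\| \leq C\varepsilon$. After composing $\Phi_2$ with a constant rotation, we have $\|h-1\| \leq C\varepsilon$. Hence $\xi = \log h$ satisfies $\|\xi\| + \|d\xi\| \leq C\varepsilon$. Let $\chi$ be a fixed function of the distance from $x_1$, equal to $0$ up to distance $7/3$ and to $1$ beyond distance $8/3$. We put $\Phi = \exp(\chi\xi) \, \Phi_1$ on $B_3(x_1)$, and $\Phi = \Phi_2$ elsewhere. This trivialization satisfies the required estimate.

Finally, $du(X) = \Phi(X) - \omega(X)u$. So $u$ is a local diffeomorphism, and hence a diffeomorphism. \\

We extend the family $\nabla^t$ to the interval $[-2,2]$. For $1 \leq t \leq 2$, we put $\nabla^t = d + (2-t) \, \omega$ in the trivialization $\Phi$. Let $\theta$ be the reflection of $E$ which reverses $e_0$. It conjugates $\nabla^1$ to $\nabla^{-1}$, and we put $\nabla^t = \theta \, \nabla^{-t} \, \theta$ for $-2 \leq t \leq -1$. The curvature of $d + s\omega$ is $s \, (d\omega + \omega \wedge \omega) + (s^2-s) \, \omega \wedge \omega$. Therefore,
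\begin{equation}
\label{small}
|F^t(x,y,v,w)| \leq C\varepsilon \, |x \wedge y| \, |v| \, |w| \qquad (1 \leq |t| \leq 2).
\end{equation}
The connection $\nabla^2$ is trivial in the trivialization $\Phi$. The connection $\nabla^{-2}$ is trivial in the oriented trivialization $\rho \, \Phi \, \theta$, where $\rho$ is a reflection of $\mathbb{R}^{n+1}$. We use these two trivializations to glue the ends of $E \times [-2,2]$. The result is an oriented bundle $\bar{E}$ of rank $n+1$ over $M \times S^1$.

\begin{lemma}
\label{euler}
The bundle $\bar{E}$ is spin, and its Euler number is $\pm 2$.
\end{lemma}

\textbf{Proof.}
The first statement holds because $H^2(S^n \times S^1;\mathbb{Z}_2) = 0$. The section $e_0$ has no zeros over $M \times [-2,2]$. At the two ends, it is represented by the maps $u$ and $-\rho \circ u$ from $M$ to $S^n$. Up to sign, the Euler number is the difference of their degrees. We have $\deg u = \pm 1$. Since $n+1$ is even, $-\rho$ reverses orientation, and so the difference is $\pm 2$. \\

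\textbf{Proof of Theorem \ref{main}.}
In view of Theorem \ref{even}, it suffices to show that $M$ is area-rigid when $\varepsilon$ is a sufficiently small absolute constant. Let $f: N \to M$ be as in the definition. Let $D_t$ be the Dirac operator on $N$ which acts on the spinor bundle of $TN \oplus \mathbb{R}$, twisted by the spinor bundle of $(f^*E,f^*\nabla^t)$. Formula (\ref{lichnerowicz}) holds for $D_t$, with the curvature term $H(f^*F^t)$ acting on $\wedge^* \mathbb{C}^{n+1}$.

We claim that $D_t$ has a nontrivial kernel for some $t \in [-2,2]$. Otherwise, the operators $D_t^2$ have a uniform positive lower bound. Choose a smooth nondecreasing map $\tau$ from $[0,1]$ onto $[-2,2]$ which is constant near the endpoints and for which the family $\nabla^{\tau(s)}$ is smooth. Consider the product of $N$ with a circle of length $L$, with arc length parameter $s$. Its Dirac operator, twisted by the spinor bundle of the pullback of $\bar{E}$, is $\bar{D} = c_0 \, \partial_s + D_{\tau(s/L)}$. Here $c_0$ is Clifford multiplication by $\partial_s$. We have
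\[\bar{D}^2 = -\partial_s^2 + D_{\tau(s/L)}^2 + c_0 \, \frac{\partial}{\partial s} D_{\tau(s/L)}.\]
The last term is a bundle endomorphism of norm $O(1/L)$. So $\bar{D}$ is injective for large $L$. This contradicts the index theorem, since the pullback of $\bar{E}$ has Euler number $\pm 2 \deg f$ by Lemma \ref{euler}. The claim is proved.

Since $f$ does not increase area, (\ref{small}) and Lemma \ref{general} imply
\[\|H(f^*F^t)\| \leq C\varepsilon \, n^2 < \frac{1}{4} \, (1-\varepsilon) \, n(n-1) \leq \frac{1}{4} \, \scal_M \circ f\]
for $1 \leq |t| \leq 2$, provided that $\varepsilon$ is below an absolute constant. For $t = 0$, the operator $H(f^*F^0)$ is the direct sum of two copies of $H(R^\mu)$, where $\mu$ denotes the singular values of $df$. Thus $H(f^*F^0) \geq -\frac{1}{4} \, \scal_M \circ f$ by Proposition \ref{area}. For $|t| \leq 1$, we have $F^t = (1-t^2) \, F^0 + t^2 \, F^1$. It follows that $\frac{1}{4} \, \scal_N + H(f^*F^t)$ is positive definite for every $t \neq 0$.

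Consequently, $D_t$ is injective for $t \neq 0$, and $D_0$ has a nontrivial kernel. As in the proof of Theorem \ref{even}, a nonzero element of this kernel is parallel, and Proposition \ref{area} forces all singular values of $df$ to equal $1$. Hence $f$ is an isometry. \\

\end{document}
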